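\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\bigO{{\cal O}}
\newcommand{\e}{\epsilon}
\newcommand{\lb}{\lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ai}{{\rm Ai}}
\newcommand{\Bi}{{\rm Bi}}
\newcommand{\Pinf}{P^{(\infty)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Pointwise small dispersion asymptotics for the KdV equation with arbitrary Schwartz initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the pointwise behavior, in the small dispersion limit, of the solution to the KdV equation with arbitrary real Schwartz initial data. At every positive time, and for all $x$ outside a set of Hausdorff dimension at most $2/3$, the solution is given by an explicit finite-gap formula, phases included, with an error $\bigO(\e^{1/2})$. The data need not be analytic, may change sign, and may have infinitely many humps. We also show that a first gradient catastrophe of order $m$ generates oscillations with at most $m/2$ phases.
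\end{abstract}

\section{Introduction and statement of results}

Let $u=u(x,t,\e)$ be the solution of the Cauchy problem
\begin{equation}\label{KdV}
u_t+6uu_x+\e^2u_{xxx}=0,\qquad u(x,0,\e)=u_0(x),
\end{equation}
where $u_0$ is a real Schwartz function independent of $\e>0$. For small $\e$, $u$ follows the Hopf equation $u_t+6uu_x=0$ up to its first gradient catastrophe, and develops rapid oscillations afterwards. It was predicted in \cite{Whitham,GP,FFM} that these are the oscillations of a slowly modulated finite-gap solution. To our knowledge, pointwise asymptotics in the oscillatory region have been proved only for analytic data with a single hump. We will prove them for every $u_0$, every $t>0$, and almost every $x$.

The modulation is encoded in a $g$-function, which we define directly in terms of $u_0$. Put $u_{\min}=\inf u_0$, $u_{\max}=\sup u_0$, and
\begin{equation}
S(y,\lb)=\int_0^y(\lb-u_0(\xi))^{1/2}d\xi,\qquad s(y,\lb)=\Re S(y,\lb).
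\end{equation}
All fractional powers are principal, and subscripts $\pm$ denote boundary values from above and below. The function $s$ is continuous on $\R\times\C$ and nondecreasing in $y$. Given $x\in\R$ and $t>0$, we look for a function $G=G(\lb;x,t)$ with the following properties.

\subsubsection*{Conditions for $G$:}
\begin{itemize}
\item[(a)] $G$ is analytic in $\C\setminus(-\infty,u_{\max}]$, $G(\bar\lb)=\overline{G(\lb)}$, and $\Re G$ extends continuously to $\C$.
\item[(b)] For every $y\in\R$, the function $|\Re G-s(y,\cdot)|$ is subharmonic in $\C$.
\item[(c)] $\lb^{-1/2}G(\lb)$ extends analytically to all large $|\lb|$, and
\[
G(\lb)=x\lb^{1/2}-4t\lb^{3/2}+\bigO(\lb^{-1/2}),\qquad\mbox{as $\lb\to\infty$.}
\]
\end{itemize}

\begin{theorem}\label{thm G}
Let $u_0$ be a real Schwartz function and let $t>0$.
\begin{itemize}
\item[(i)] For every $x\in\R$ there is exactly one function $G$ satisfying (a)--(c).
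\item[(ii)] There is a unique continuous function $Y:\C\to\R$ such that $\Re G(\lb)=s(Y(\lb),\lb)$. Its restriction to $\R$ is a strictly decreasing bijection of $\R$.
\item[(iii)] Let $D(\lb)=\lb-u_0(Y(\lb))$ for $\lb\in\R$. Call a zero $\lb_*$ of $D$ \emph{simple} if $|D(\lb)|\geq c|\lb-\lb_*|$ near $\lb_*$ for some $c>0$, and call $(x,t)$ \emph{regular} if all zeros of $D$ are simple. The set of $x$ for which $(x,t)$ is not regular has Hausdorff dimension at most $2/3$. At a regular point, $D$ has a finite, odd number of zeros and changes sign at each of them.
\end{itemize}
\end{theorem}

The zeros of $D$ are the heights at which the decreasing curve $y=Y(\lb)$ meets the graph $\lb=u_0(y)$. At a regular point we denote them by $\lb_0>\lb_1>\dots>\lb_{2g}$ and call $g$ the genus. We have $D>0$ on the \emph{gaps}
\[
\Gamma_0=(\lb_0,+\infty),\qquad \Gamma_j=(\lb_{2j},\lb_{2j-1}),\quad j=1,\dots,g,
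\]
and $D<0$ on the $g+1$ remaining open intervals, the \emph{bands}. We will see that
\begin{equation}\label{Omega}
\Omega_j=\Im\big(G_+(\lb)-S_+(Y(\lb),\lb)\big),\qquad \lb\in\Gamma_j,
\end{equation}
does not depend on $\lb$, and that $\Omega_0=0$. Write $\Omega=(\Omega_1,\dots,\Omega_g)$.

Let $\omega=(\omega_1,\dots,\omega_g)$ be the holomorphic differentials $\omega_i=r_i(\lb)\prod_j(\lb-\lb_j)^{-1/2}d\lb$, with $r_i$ a polynomial of degree less than $g$, normalized by $2\int_{\Gamma_j}\omega_i=\delta_{ij}$ for $1\le j\le g$. Define $A(\lb)$ and $\mathbf k\in\R^g$ by
\begin{equation}
A(\lb)=\int_\lb^{+\infty}\omega=\mathbf k\lb^{-1/2}+\bigO(\lb^{-3/2}).
\end{equation}
On $\Gamma_j$, the jump $A_+-A_-$ is the $j$-th column of the period matrix $\tau$, which is symmetric and purely imaginary with $\Im\tau>0$. The theta function $\vartheta(z)=\sum_{n\in\mathbb Z^g}e^{\pi i n\cdot\tau n+2\pi i n\cdot z}$ is positive on $\R^g$. Our main result is the following.

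\begin{theorem}\label{thm main}
Let $u_0$ be a real Schwartz function and let $(x,t)$, $t>0$, be regular. Then, as $\e\to0$,
\begin{equation}\label{main}
u(x,t,\e)=\sum_{j=0}^{2g}(-1)^j\lb_j+2(\partial_{\mathbf k}^2\log\vartheta)\Big(\frac{\Omega}{\pi\e}\Big)-2(\partial_{\mathbf k}^2\log\vartheta)(0)+\bigO(\e^{1/2}),
\end{equation}
where $\partial_{\mathbf k}=\mathbf k\cdot\nabla_z$. In particular, (\ref{main}) holds for every $t>0$ and almost every $x$.
\end{theorem}

\begin{remark}
For $g=0$, (\ref{main}) reads $u=\lb_0+\bigO(\e^{1/2})$. For $g=1$ it is the cnoidal wave
\[
u=\lb_1+\lb_2-\lb_0+2(\lb_0-\lb_2)\,{\rm dn}^2\Big(\frac{2K\Omega_1}{\pi\e}+K\Big)+\bigO(\e^{1/2}),
\]
with squared modulus $(\lb_1-\lb_2)/(\lb_0-\lb_2)$ and quarter period $K$.
\end{remark}

\begin{remark}
We do not describe $u$ at the points which are not regular. There one expects the Painlev\'e and solitonic asymptotics found for analytic one-hump data in \cite{CG1,CG2,CG3,Claeys}. The exponent $1/2$ comes from a linear approximation in the local parametrices, and we do not claim that it is optimal.
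\end{remark}

\subsection{Whitham equations and gradient catastrophes}

At a regular point, let $p_1$ and $p_3$ be the quasi-momentum and the quasi-energy. They are analytic in $\C\setminus(-\infty,\lb_0]$, their real parts are continuous in $\C$, harmonic off the closed bands and zero on the bands, and
\[
p_1(\lb)=\lb^{1/2}+\bigO(\lb^{-1/2}),\qquad p_3(\lb)=-4\lb^{3/2}+\bigO(\lb^{-1/2}),\qquad\mbox{as $\lb\to\infty$.}
\]

The first catastrophe of the Hopf solution occurs at $t_c=1/\max(-6u_0')$. Let $\xi_c$ be a point where the maximum is attained, put $u_c=u_0(\xi_c)$ and $x_c=\xi_c+6t_cu_c$, and let $f_L$ be the inverse of $u_0$ near $\xi_c$. As in \cite{Claeys}, the catastrophe at $(x_c,t_c)$ has order $m$, necessarily even, if
\[
f_L''(u_c)=\dots=f_L^{(m)}(u_c)=0,\qquad f_L^{(m+1)}(u_c)\neq0.
\]

\begin{theorem}\label{thm W}
\begin{itemize}
\item[(i)] Suppose that $(x_0,t_0)$ is regular and that $u_0'(Y(\lb_j))\neq0$ for all $j$. In a neighborhood of $(x_0,t_0)$, all points are regular with the same genus, (\ref{main}) holds uniformly, and
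\[
\partial_xG=p_1,\qquad \partial_tG=p_3.
\]
Hence the $\lb_j$ satisfy the Whitham equations $\partial_tp_1=\partial_xp_3$ in the sense of distributions. If $u_0$ has countably many critical points, then for each $t_0$ the condition on $u_0'$ excludes only countably many $x_0$.
\item[(ii)] If the catastrophe at $(x_c,t_c)$ has order $m$, then all regular points in a neighborhood of $(x_c,t_c)$ have genus at most $m/2$.
\end{itemize}
\end{theorem}

For $m=2$, this gives the picture of Gurevich and Pitaevskii for arbitrary Schwartz data: almost everywhere in an $\e$-independent neighborhood of the catastrophe, $u$ is either non-oscillatory or a modulated cnoidal wave to leading order.

\subsection{Earlier work}

Lax and Levermore \cite{LL} and Venakides \cite{V1} found the weak limit of $u$ for one-hump data, after replacing the scattering data by their WKB approximation. The theta function form of the oscillations was derived under an ansatz in \cite{V2}. Deift, Venakides, and Zhou \cite{DVZ} obtained it with the phases from a Riemann-Hilbert (RH) problem, for analytic one-hump data and WKB scattering data. For analytic negative one-hump data, Claeys and Grava used the exact reflection coefficient to treat the generic catastrophe \cite{CG1}, confirming a conjecture of Dubrovin \cite{Dubrovin} in this case, and the two edges of the oscillatory zone \cite{CG2,CG3}. Claeys \cite{Claeys} treated catastrophes of every order in the same class. The Whitham equations themselves were studied in \cite{Tian,GT,Grava}, and the bound in Theorem \ref{thm W}\,(ii) is a local version of Grava's bound \cite{Grava} for monotone data. We refer to \cite{GK} for numerical comparisons, and to \cite{GGM} for the Benjamin-Ono equation, where an explicit solution formula is available.

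The RH approach to (\ref{KdV}) needs precise control of the scattering data, and this is where analyticity and the one-hump condition enter. We avoid it by transporting WKB solutions of the initial Schr\"odinger equation from the point $(Y(\lb),0)$, which depends on the spectral parameter, to $(x,t)$. Only the behavior of $u_0$ near $Y(\lb)$ then matters.

Several ingredients are borrowed. Condition (b) is modeled on Kruzhkov's definition of entropy solutions \cite{Kr}, and takes the place of the Lax-Levermore inequalities. The squaring argument in Lemma \ref{lemma Q} goes back to Lewy \cite{Lewy}, see also \cite{DKM}. The use of a monotone family to obtain generic regularity follows \cite{KM,FR}. The $\bar\partial$ form of the steepest descent method is due to McLaughlin and Miller \cite{MM}, and the global parametrix is that of \cite{IM,DVZ,DKMVZ}.

\subsubsection*{Outline}
Section \ref{sec G} contains the proof of Theorem \ref{thm G} and the expansion of $G$ near the zeros of $D$. In Section \ref{sec RH} we derive a $\bar\partial$-RH problem from the Lax pair and prove Theorem \ref{thm main}. Theorem \ref{thm W} is proved in Section \ref{sec W}.

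\section{The $g$-function}\label{sec G}

We write $k=\lb^{1/2}$, $\eta=\Im\lb$, $a^{\pm}=\max(\pm a,0)$, $\mathcal I=[u_{\min},u_{\max}]$, and
\[
h=\Re G,\qquad v_y=h-s(y,\cdot).
\]
The notation $a\asymp b$ means that $cb\le a\le Cb$ with positive constants $c,C$. Condition (b) says that $v_y^+$ and $v_y^-$ are subharmonic.

The functions $h$ and $s$ are even in $\eta$ and harmonic off $\R$. Their Laplacians are therefore carried by $\R$, and equal twice the normal derivative from above. In particular
\begin{equation}
\Delta s(y,\cdot)=n(y,\lb)d\lb,\qquad n(y,\lb)=\int_0^y\nu(\xi,\lb)d\xi,\qquad \nu(\xi,\lb)=\frac{1_{u_0(\xi)>\lb}}{\sqrt{u_0(\xi)-\lb}}.
\end{equation}
For $y<y'$ and $\lb$ in a bounded set we have
\begin{equation}\label{Hopf}
s(y',\lb)-s(y,\lb)\geq c(y'-y)|\eta|.
\end{equation}
Expand $S$ and $G$ in odd powers of $k$ and use $u_0\in L^1$. Condition (c) then gives, for large $|\lb|$,
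\begin{equation}\label{far}
v_y(\lb)=\Re k\,\big[x-y-4t(2\Re\lb-|\lb|)+\rho(y,\lb)\big],
\end{equation}
where $\rho,\partial_y\rho=\bigO(|\lb|^{-1})$ and $\nabla_\lb\rho=\bigO(|\lb|^{-2})$, uniformly in $y$. If the $v_y^\pm$ are subharmonic, (\ref{far}) and the maximum principle show that for each $r$ there is an $L$ with
\begin{equation}\label{bracket}
s(-L,\lb)\le h(\lb)\le s(L,\lb),\qquad\mbox{for $|\lb|\le r$.}
\end{equation}
In particular $h=0$ on $(-\infty,u_{\min}]$.

\subsection{Existence and uniqueness}

Let
\[
h_0(\lb)=\Re\big[(x-6tu_{\min})(\lb-u_{\min})^{1/2}-4t(\lb-u_{\min})^{3/2}\big].
\]
This function vanishes on $(-\infty,u_{\min}]$ and is harmonic elsewhere, and (c) implies $h-h_0\to0$ at infinity. The next lemma shows that $G$ is unique and that $h$ is locally Lipschitz in $(x,t)$.

\begin{lemma}\label{lemma comp}
Let $G$ and $\tilde G$ satisfy (a)--(c) for $(x,t)$ and $(\tilde x,\tilde t)$ respectively. Then
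\begin{equation}\label{Lip}
|(h-h_0)-(\tilde h-\tilde h_0)|\le\max_{\mathcal I}|h_0-\tilde h_0|\qquad\mbox{on $\C$.}
\end{equation}
If $\tilde t=t$ and $\tilde x>x$, then for $\lb$ in a bounded set
\begin{equation}\label{mono}
\tilde h-h\geq(\tilde x-x)\Re(\lb-u_{\max})^{1/2}\geq c(\tilde x-x)|\eta|.
\end{equation}
\end{lemma}
\begin{proof}
At a point where $h>\tilde h$, (\ref{bracket}) provides a $y$ with $h>s(y,\cdot)>\tilde h$. So $h-\tilde h$ is subharmonic on $\{h>\tilde h\}$.

The function $(h-h_0)-(\tilde h-\tilde h_0)$ vanishes on $(-\infty,u_{\min}]$ and at infinity, and is harmonic off $(-\infty,u_{\max}]$. It is thus subharmonic wherever it exceeds $\max_{\mathcal I}|h_0-\tilde h_0|$, and by the maximum principle this set is empty. Exchanging $G$ and $\tilde G$ gives (\ref{Lip}).

In the second case, $(h-\tilde h)^+$ is subharmonic and vanishes for large $|\lb|$, so $\tilde h\geq h$. Now (\ref{mono}) follows from the maximum principle in $\C\setminus(-\infty,u_{\max}]$.
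\end{proof}

To construct $G$, let $\mathcal H$ be the Hilbert space of functions $w\in H^1_{\rm loc}(\C)$ which are even in $\eta$, have $\nabla w\in L^2$, and have zero trace on $(-\infty,u_{\min}]$. Define
\begin{align*}
&E(w)=\frac12\iint_\C|\nabla w|^2+\int_{\mathcal I}j\big(\lb,h_0(\lb)+w(\lb)\big)d\lb,\\
&j(\lb,a)=\int_0^{\infty}(a-s(y,\lb))^+\nu(y,\lb)dy+\int_{-\infty}^0(a-s(y,\lb))^-\nu(y,\lb)dy\in[0,\infty].
\end{align*}
The functional $E$ is convex and coercive, and it is lower semicontinuous by Fatou's lemma. It is finite if $h_0+w$ vanishes on $\mathcal I$. Let $w$ be its minimizer and put $h=h_0+w$.

The function $w$ is harmonic off $(-\infty,u_{\max}]$. In the variable $(\lb-u_{\min})^{1/2}$, odd reflection extends it to a harmonic function with finite Dirichlet integral near infinity. It is therefore the real part of a series in odd negative powers of this variable, with real coefficients. So $h=\Re G$ for a symmetric function $G$ which is analytic off $(-\infty,u_{\max}]$ and satisfies (c).

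\medskip\noindent{\bf Subharmonicity.}
Fix $y$. Since $s$ is nondecreasing in its first argument, the definition of $j$ gives
\[
j(\lb,a')\le j(\lb,a)-n(y,\lb)(a-a'),\qquad\mbox{if $s(y,\lb)\le a'\le a$.}
\]
Let $\varphi\geq0$ be an even test function and let $\psi=\varphi\min(1,v_y^+/\delta)$, with $\delta>0$. Then $\psi\in\mathcal H$, because $v_y=0$ on $(-\infty,u_{\min}]$. Comparing $E(w-r\psi)$ with $E(w)$ as $r\downarrow0$, we find
\[
\iint\nabla w\cdot\nabla\psi+\int_{\mathcal I}n(y,\lb)\psi\,d\lb\le0 .
\]
We have $\iint\nabla h_0\cdot\nabla\psi=0$ and $\iint\nabla s(y,\cdot)\cdot\nabla\psi=-\int_{\mathcal I}n\psi$, so this reads $\iint\nabla v_y\cdot\nabla\psi\le0$. Drop the nonnegative term in which the derivative falls on $\min(1,v_y^+/\delta)$, and let $\delta\to0$. We obtain $\iint\nabla v_y^+\cdot\nabla\varphi\le0$, so $v_y^+$ is subharmonic in the sense of distributions. The same argument applies to $v_y^-$. Hence (\ref{bracket}) holds off the real line.

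\medskip\noindent{\bf Continuity.}
Suppose that $\liminf h<\limsup h$ as $\lb$ tends to a real point $\lb_*$ through non-real values. By (\ref{bracket}) we can choose $y$ such that $s(y,\lb_*)$ lies strictly between these two numbers. The subharmonic representatives of $v_y^+$ and $v_y^-$ are then both positive at $\lb_*$. By the mean value inequality and upper semicontinuity, each is positive on a set of density one at $\lb_*$. This contradicts $v_y^+v_y^-=0$. So $h$ is continuous, and Theorem \ref{thm G}\,(i) is proved.

\subsection{The function $Y$}

\begin{lemma}\label{lemma Lambda}
For every $y$ there is a real number $\Lambda=\Lambda(y;x,t)$ with the following properties.
\begin{itemize}
\item[(i)] Every real point to the left (right) of $\Lambda$ has a neighborhood in which $v_y>0$ ($v_y<0$) off the real line. Hence $v_y$ and the measure $\Delta v_y$ are nonnegative on $(-\infty,\Lambda)$ and nonpositive on $(\Lambda,\infty)$.
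\item[(ii)] The function $|\lb-\Lambda|^{-1}$ is locally integrable with respect to $|\Delta v_y|$, and $v_y(\Lambda+i\eta)=o(\eta)$ as $\eta\to0$.
\item[(iii)] $\Lambda$ is continuous in $(y,x,t)$, strictly increasing in $x$, and strictly decreasing in $y$ from $+\infty$ to $-\infty$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By (\ref{far}), $v_y$ has exactly one zero on each large open semicircle in the upper half plane $\C_+$. It lies near $\arg\lb=\pi/3$, and $v_y$ is positive on the side of the negative axis. By symmetry, a component of $\{v_y>0\}\cap\C_+$ is the upper part of a component of $\{v_y>0\}$, which is unbounded because $v_y^+$ is subharmonic. The same holds for $\{v_y<0\}$. So the harmonic function $v_y$ has exactly two nodal domains in $\C_+$, and its zero set there is a single smooth curve.

One end of this curve goes to infinity, and the other accumulates on a compact real interval. Suppose that this interval has interior points. Then $v_y$ vanishes on it, and $v_y/\eta$ continues real analytically across it and vanishes on it too. This forces $v_y\equiv0$, which is false. So the curve ends at a point $\Lambda$, and (i) follows.

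(ii) Translate $\Lambda$ to $0$. Near $0$, $v_y$ is the logarithmic potential of $\sigma=\Delta v_y|_{[-r,r]}$ plus a harmonic function which is even in $\eta$. The measure $\sigma$ has no atoms, since $v_y^\pm$ are continuous. By (i), for small $\delta>0$,
\[
0\geq v_y(\delta)-v_y(-\delta)=\frac1{2\pi}\int\log\left|\frac{\delta+|w|}{\delta-|w|}\right|d|\sigma|(w)+\bigO(\delta).
\]
Dividing by $\delta$ and using Fatou's lemma, we get $\int|w|^{-1}d|\sigma|<\infty$. Since $v_y(0)=0$, dominated convergence gives
\[
v_y(i\eta)=\frac1{4\pi}\int\log\Big(1+\frac{\eta^2}{w^2}\Big)d\sigma(w)+\bigO(\eta^2)=o(\eta).
\]

(iii) The function $v_y$ decreases with $y$ and increases with $x$, and hence so does $\Lambda$. The monotonicity is strict by (ii), (\ref{Hopf}), and (\ref{mono}). The limits as $y\to\pm\infty$ follow from (\ref{bracket}).

Let $(y_n,x_n,t_n)\to(y,x,t)$ and $\Lambda_n\to\Lambda'\in[-\infty,\infty]$. By (\ref{Lip}), $v_y$ and $\Delta v_y$ have the signs in (i) with respect to $\Lambda'$ as well. If $\Lambda'\neq\Lambda$, both vanish on an interval, which forces $v_y\equiv0$. So $\Lambda'=\Lambda$.
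\end{proof}

For non-real $\lb$, $s(\cdot,\lb)$ is a strictly increasing bijection of $\R$, and this determines $Y(\lb)$. On $\R$ we define $Y$ as the inverse of $\Lambda$. If $\lb_*$ is real and $y<Y(\lb_*)<y'$, then $v_y>0>v_{y'}$ at non-real points near $\lb_*$, so that $y<Y<y'$ there. This proves Theorem \ref{thm G}\,(ii).

Near $\lb_*$ we also have $\Delta v_y\geq0\geq\Delta v_{y'}$. Comparing with such $y$ and $y'$ gives the following for any $\xi\in\R$.
\begin{itemize}
\item[(G)] If $u_0<\lb_*$ on the closed interval between $\xi$ and $Y(\lb_*)$, then $v_\xi$ is harmonic near $\lb_*$.
\item[(B)] If $u_0>\lb_*$ on that interval, then $v_\xi=0$ on the real line near $\lb_*$.
\end{itemize}
In case (G), $\Im(G-S(\xi,\cdot))_+$ is locally constant on the real line and does not depend on $\xi$. So (\ref{Omega}) is constant on every interval where $D>0$. It vanishes for $\lb>u_{\max}$.

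\subsection{Behavior near the zeros of $D$}

When we study a single zero $\lb_*$ of $D$, we translate $\lb$, $u_0$, and $y$ so that $\lb_*=0$ and $Y(\lb_*)=0$. Then $u_0(y)=-by+\bigO(y^2)$ for some real $b$. We will show that $D$ changes sign at a simple zero, and that for every fixed $L$,
\begin{equation}\label{edge}
G(\lb)-S(y,\lb)=i\Omega_*+\Theta(y,\lb)+\bigO(|\lb|^{5/2}),\qquad \lb\to0,\quad\eta>0,\quad|y|\le L|\lb|.
\end{equation}
Here $\Omega_*$ is the constant (\ref{Omega}) of the adjacent gap, and for some real $\kappa$,
\begin{equation}\label{Theta}
\Theta(y,\lb)=\begin{cases}\frac{2}{3b}\big[(\kappa\lb)^{3/2}-(\lb+by)^{3/2}\big],&b\neq0,\\[1ex] \kappa\lb^{3/2}-y\lb^{1/2},&b=0.\end{cases}
\end{equation}
If $b\neq0$, then $\kappa\neq0$ and the gap lies on the side $\kappa\lb>0$. If $b=0$, the gap lies on the right.

\begin{lemma}\label{lemma crit}
A zero of $D$ with $b=0$ is always simple, and (\ref{edge}) holds.
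\end{lemma}
\begin{proof}
Choose $\delta>0$ such that $|u_0(y)|\le r/4$ for $|y|\le\delta\sqrt r$ and small $r>0$.

If $Y(-r)>\delta\sqrt r$, then on $[-2r,-r]$ we have $\Delta v_0\geq\Delta(s(\delta\sqrt r,\cdot)-s(0,\cdot))\geq\frac23\delta\,d\lb$. By Lemma \ref{lemma Lambda}\,(ii) this is impossible for small $r$. So $0<Y(-r)\le\delta\sqrt r$, and $v_0(-r)=0$ by (B).

Thus $v_0\le0$ on the real line near $0$. Since $v_0(i\eta)=o(\eta)$, the Poisson formula shows that $|v_0(\lb)|\lb^{-2}$ is integrable near $0$. If $Y(r)<-\delta\sqrt r$, then $v_0\le s(-\delta\sqrt r,\cdot)-s(0,\cdot)\le-\delta r/2$ on $[r,2r]$, which is again impossible for small $r$.

Hence $|D(\lb)-\lb|\le|\lb|/4$ near $0$, so the zero is simple. By (B) and (G), $v_0$ vanishes to the left of $0$ and is harmonic across the real line to the right of $0$. By reflection in the variable $\lb^{1/2}$, $G-S(0,\cdot)-i\Omega_*$ is $\lb^{1/2}$ times an analytic function with real Taylor coefficients. The first coefficient vanishes because $v_0(i\eta)=o(\eta)$. Finally, $S(y,\lb)-S(0,\lb)=y\lb^{1/2}+\bigO(|\lb|^{5/2})$ for $|y|\le L|\lb|$.
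\end{proof}

For the case $b\neq0$, we call a \emph{chart} a pair $(\mathcal J,\mathcal K)$ of bounded open intervals such that $u_0'\neq0$ on $\overline{\mathcal J}$ and $\overline{\mathcal K}\subset u_0(\mathcal J)$. We say that $(x,t)$ belongs to the chart if $Y(\overline{\mathcal K})\subset\mathcal J$, which is an open condition.

Let $y_1$ be the endpoint of $\mathcal J$ at which $u_0$ is largest, and put $w_1=u_0(y_1)$ and $\varsigma=-{\rm sgn}\,u_0'$. Let $f$ be the absolute value of the derivative of the inverse of $u_0|_{\overline{\mathcal J}}$. Then
\begin{equation}\label{Sf}
\varsigma\big(S(y,\lb)-S(y_1,\lb)\big)=\int_{u_0(y)}^{w_1}(\lb-w)^{1/2}f(w)dw,\qquad y\in\mathcal J.
\end{equation}
The function $a(\lb)=\int_\lb^{w_1}(w-\lb)^{1/2}f(w)dw$ is smooth on $\overline{\mathcal K}$. Let $\alpha$ be a smooth extension of $a'$ to $\C$ such that $\bar\partial\alpha$ vanishes to infinite order on $\mathcal K$. In $\C_+$ we define
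\[
\Phi=\varsigma\big(G-S(y_1,\cdot)\big),\qquad v=\Re\Phi,\qquad\phi=\Phi'-i\alpha,\qquad Q=\phi^2,
\]
and we put $Q(\bar\lb)=\overline{Q(\lb)}$.

\begin{lemma}\label{lemma Q}
Let $(x,t)$ belong to a chart.
\begin{itemize}
\item[(i)] $Q$ is smooth in the disk with diameter $\mathcal K$, and $\bar\partial Q$ vanishes to infinite order on $\mathcal K$. All derivatives of $Q$ are bounded on compact subsets of the disk, uniformly for bounded $(x,t)$ in the chart, and they depend continuously on $(x,t)$.
\item[(ii)] On $\mathcal K$ we have
\begin{equation}\label{vD}
v\asymp(D^+)^{3/2},\qquad\Re\phi=v',\qquad\Im\phi\asymp(D^-)^{1/2}.
\end{equation}
\item[(iii)] $Q$ vanishes at every zero $\lb_*\in\mathcal K$ of $D$, and this zero is simple if and only if $Q'(\lb_*)\neq0$. In that case $D$ changes sign at $\lb_*$ and (\ref{edge}) holds.
\end{itemize}
\end{lemma}
\begin{proof}
On $\mathcal K$, $v$ is the real part of (\ref{Sf}) at $y=Y(\lb)$, which gives the first relation in (\ref{vD}). The Laplacian of the real part of (\ref{Sf}) has a density which is continuous in $(y,\lb)$. Squeezing between $y<Y(\lb)<y'$, we see that $\Delta v$ has this density, evaluated at $y=Y(\lb)$. So $\Phi'$ is locally the Cauchy transform of a bounded density plus an analytic function. It has boundary values in $L^2_{\rm loc}$ and grows at most like $|\log\eta|$. Since $\Delta v=-2\Im\Phi'_+d\lb$, we have almost everywhere on $\mathcal K$
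\[
\Re\phi=v',\qquad\Im\phi=\frac12\int_\lb^{\lb+D^-(\lb)}(w-\lb)^{-1/2}f(w)dw .
\]

Now $v'=0$ almost everywhere on $\{v=0\}$, and $\Im\phi=0$ on $\{v>0\}$. So $Q$ has real boundary values in $L^1_{\rm loc}$, and its distributional $\bar\partial$ derivative has no boundary term. In $\C_+$ we have $\bar\partial Q=-2i\phi\,\bar\partial\alpha$. This is smooth and flat on $\mathcal K$, because the derivatives of $\phi$ grow at most like powers of $1/\eta$. Elliptic regularity gives the smoothness and the uniform bounds, and continuity in $(x,t)$ follows from these bounds and (\ref{Lip}). As a square root of $Q$, $\phi$ is continuous up to $\mathcal K$, so (\ref{vD}) holds everywhere. This proves (i) and (ii).

At a zero of $D$, the nonnegative function $v$ has a minimum and $\Im\phi=0$, so $\phi=0$. Translate the zero to the origin. If $Q'(0)=0$, then $\phi=\bigO(|\lb|)$ and $v=\bigO(|\lb|^2)$. By (\ref{vD}) we get $D=\bigO(|\lb|^{4/3})$, and the zero is not simple.

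Suppose that $Q'(0)\neq0$. On the side where $Q<0$, (\ref{vD}) gives $-D\asymp|\lb|$. On the other side $v\asymp|\lb|^{3/2}$, so $D\asymp|\lb|$. Let $a_2$ be the quadratic Taylor polynomial of $a$. Integrating $\Phi'=i\alpha+\phi$ and using $v\geq0$, we obtain
\[
\Phi(\lb)={\rm const}+ia_2(\lb)+\frac{2}{3|b|}(\kappa\lb)^{3/2}+\bigO(|\lb|^{5/2}),
\]
where $\kappa$ has the sign of $Q'(0)$.

We have $f(0)=1/|b|$. Two integrations by parts show that $\int_0^{w_1}(\lb-w)^{1/2}f(w)dw-\frac{2}{3|b|}\lb^{3/2}$ is a quadratic polynomial up to $\bigO(|\lb|^{5/2})$ in $\C_+$. Comparing with $a(\lb)$ for $\lb<0$ identifies this polynomial as $ia_2$. So for $|y|\le L|\lb|$, (\ref{Sf}) equals
\[
ia_2(\lb)+\frac{2}{3|b|}(\lb+by)^{3/2}+\bigO(|\lb|^{5/2}).
\]
Subtracting the two expansions gives (\ref{edge}). The constant is identified by letting $\lb\to0$ in the gap.
\end{proof}

\subsection{Almost every point is regular}

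The zeros of $D$ form a closed subset of $\mathcal I$, and $D(\lb)\to\pm\infty$ as $\lb\to\pm\infty$. Simple zeros are isolated sign changes, so the last statement of Theorem \ref{thm G}\,(iii) holds.

Fix $t$. If $(x,t)$ is not regular, then by Lemmas \ref{lemma crit} and \ref{lemma Q} it belongs to a chart with rational endpoints in which $D$, $Q$, and $Q'$ have a common zero $\lb(x)$. By countable decomposition it suffices to consider one chart, with $x$ in a bounded set and $\lb(x)$ in a fixed short compact subinterval of $\mathcal K$. There are two cases.

\medskip\noindent{\bf The case $Q''(\lb(x))=0$.}
By Lemma \ref{lemma Q}\,(i), $|\phi(\lb)|\le C|\lb-\lb(x)|^{3/2}$ in the closed upper half plane near $\lb(x)$. Let $x$ and $\tilde x$ be two such points, and let $r>0$ be small with $r\geq|\lb(x)-\lb(\tilde x)|$.

We have $v(\lb(x))=0$ and $\tilde v(\lb(x))\le Cr^{5/2}$. The gradient of $\tilde v-v$ has modulus $|\tilde\phi-\phi|\le Cr^{3/2}$ on the segment from $\lb(x)$ to $\lb(x)+ir$. So $|\tilde h-h|\le Cr^{5/2}$ at $\lb(x)+ir$. Together with (\ref{mono}), this gives
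\[
|x-\tilde x|\le C|\lb(x)-\lb(\tilde x)|^{3/2}.
\]
These points $x$ therefore form a set of Hausdorff dimension at most $2/3$.

\medskip\noindent{\bf The case $Q''(\lb(x))\neq0$.}
Here $\phi\sim c(\lb-\lb(x))$ with $c^2$ real. Since $\Im\phi\geq0$ on both sides of $\lb(x)$, $c$ is real. Hence $Q\geq0$ and $\Im\phi=0$ on an open interval $\mathcal K_x\ni\lb(x)$ with rational endpoints.

Let $\tilde x$ belong to the chart, with $\varsigma(\tilde x-x)>0$. Then $\tilde v-v\geq0$ by (\ref{mono}), with strict inequality off $\R$. On $\mathcal K_x$ we have $\Delta(\tilde v-v)=-2\Im\tilde\phi\,d\lb\le0$. By the minimum principle, $\tilde v>v\geq0$ on $\mathcal K_x$, so $\tilde D$ has no zero there. The map $x\mapsto\mathcal K_x$ is therefore injective, and there are only countably many such $x$.

This completes the proof of Theorem \ref{thm G}.

\section{Asymptotic analysis}\label{sec RH}

We now fix a regular point $(x,t)$ and write $d=d(\lb)=\min_j|\lb-\lb_j|$. We use the matrices
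\[
N(\zeta)=\frac1{\sqrt2}\begin{pmatrix}\zeta^{-1/4}&\zeta^{-1/4}\\-\zeta^{1/4}&\zeta^{1/4}\end{pmatrix},\qquad\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Note that $\det N=1$, and that $N_+=-iN_-\sigma_1$ on the negative axis.

\subsection{Estimates for $Y$}

\begin{lemma}\label{lemma Y}
The function $Y$ is Lipschitz on $\C$, we have $|\lb-u_0(Y(\lb))|\asymp d(\lb)$, and
\begin{equation}\label{Yfar}
Y(\lb)=x-4t(2\Re\lb-|\lb|)+\bigO(|\lb|^{-1}),\qquad\mbox{as $\lb\to\infty$.}
\end{equation}
Near a zero of $D$, translated to the origin, $(\lb+bY(\lb))/|\lb|$ converges uniformly as $|\lb|\to0$ to a continuous nonvanishing function of $\arg\lb\in[0,\pi]$. The limit is real and negative only in the direction of the band.
\end{lemma}
\begin{proof}
We apply the implicit function theorem to $v_y(\lb)=0$, noting that $\partial_yv_y=-\Re(\lb-u_0(y))^{1/2}$. It applies directly off the real line, and by (G) also near points of the gaps. Near a point of a band, $v_y$ extends by odd reflection thanks to (B), and we apply it to $v_y/\eta$. For large $|\lb|$ we apply it to the bracket in (\ref{far}), which also gives (\ref{Yfar}).

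Near a zero of $D$, consider $V_r(w,z)=r^{-3/2}v_{rw}(rz)$ for $\frac12\le|z|\le2$, $\Im z\geq0$, and bounded $w$. By (\ref{edge}), $V_r\to V_0=\Re\Theta$ uniformly as $r\to0$. For non-real $z$, $V_0(\cdot,z)$ has a unique zero, which is simple.

Let $z$ be real with $|z|=1$, and let $b\neq0$. In the direction of the gap, $V_0$ has a simple zero at $z+bw=|\kappa|$. In the direction of the band, $V_0/\Im z$ has a simple zero at $z+bw=-|\kappa|^3$. If $b=0$, the zero is $w=\kappa(2\Re z-|z|)$ for all $z$.

Near each of these zeros, $V_r$ is harmonic in $z$, after even or odd reflection according to (G) or (B). Moreover $\partial_wV_r=-\Re(z-u_0(rw)/r)^{1/2}$ converges smoothly there. So $V_r$, or $V_r/\Im z$ on the band side, converges in $C^1$. By the implicit function theorem and the compactness of the semicircle, $Y(rz)/r$ has bounded gradient and converges uniformly to the zero just described. At this zero $z+bw\neq0$, and the remaining statements follow.
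\end{proof}

\subsection{Global parametrix}

\subsubsection*{RH problem for $\Pinf$:}
\begin{itemize}
\item[(a)] $\Pinf:\C\setminus(-\infty,\lb_0]\to\C^{2\times2}$ is analytic, and it is $\bigO(d^{-1/4})$ near each $\lb_j$.
\item[(b)] We have the jump relations
\begin{equation}\label{jumps}
\Pinf_+=-i\Pinf_-\sigma_1\ \mbox{ on the bands},\qquad\Pinf_+=\Pinf_-e^{2i\Omega_j\sigma_3/\e}\ \mbox{ on $\Gamma_j$}.
\end{equation}
\item[(c)] As $\lb\to\infty$, $\Pinf(\lb)=\big(I+P_1\lb^{-1}+\bigO(\lb^{-2})\big)N(\lb)$.
\end{itemize}

Put $\gamma(\lb)=\prod_j(\lb-\lb_j)^{-(-1)^j/4}$. For $z\in\R^g$, define the row vector
\[
\Pi(\lb;z)=\frac{\gamma(\lb)\,\vartheta(0)}{\sqrt2\,\vartheta(z)\,\vartheta(A(\lb))}\Big(\vartheta(A(\lb)-z),\ \vartheta(A(\lb)+z)\Big).
\]
On the bands, $A_++A_-\in\mathbb Z^g$ and $\gamma_+=-i\gamma_-$. On the gaps, $\gamma$ has no jump. By the periodicity properties of $\vartheta$, the vector $\Pi$ has the jumps (\ref{jumps}) if $z=\Omega/(\pi\e)$.

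The vectors $A_+(\lb_{2j-1})$, $j=1,\dots,g$, are odd half-periods. By Riemann's theorem \cite[Chapter VI]{FK}, $\vartheta(A)$ has exactly $g$ zeros on the Riemann surface, so these are all of them. Hence $\Pi$ satisfies (a). We take $\Pi$ as the first row of $\Pinf$.

Define $\mathbf k'\in\R^g$ by $p_{1,+}-p_{1,-}=2\pi i\mathbf k_j'$ on $\Gamma_j$. The jumps of $\Pi(\lb;z+X\mathbf k')e^{-Xp_1(\lb)\sigma_3}$ do not depend on $X$. Its $X$-derivative at $X=0$, minus a suitable constant multiple of $\Pi$, gives a second row for which (c) holds. By Liouville's theorem, $\det\Pinf=1$. The solution is continuous and periodic in $z\in\R^g$, so all bounds on it are uniform in $\e$.

Expanding at infinity, we find
\begin{equation}\label{U}
2\lb^{1/2}\Pinf_{11}\Pinf_{12}=1+\frac{U}{2\lb}+\bigO(\lb^{-2}),
\end{equation}
where $U$ denotes the right-hand side of (\ref{main}) without the error term. We also need the bound
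\begin{equation}\label{kernel}
\big|\Pinf(w)^{-1}\Pinf(\lb)\big|\le C\,\frac{(d(w)+|w-\lb|)^{1/2}}{d(w)^{1/4}d(\lb)^{1/4}}.
\end{equation}
Near $\lb_j$, $\Pinf$ is an analytic matrix with bounded inverse, times $N(\pm(\lb-\lb_j))$, times a piecewise constant unitary matrix. This gives (\ref{kernel}) when $w$ and $\lb$ are near the same $\lb_j$, and (c) gives it when both are large. In the remaining cases it follows from $|\Pinf|\le C\max(d^{-1/4},d^{1/4})$.

\subsection{WKB solutions and the Lax pair}

Equation (\ref{KdV}) is the compatibility condition of
\begin{equation}\label{Lax}
\e^2\psi_{xx}+u\psi=\lb\psi,\qquad\psi_t=u_x\psi-(2u+4\lb)\psi_x.
\end{equation}
For our fixed $(x,t)$, let $T(y,\lb)$ be the row vector such that every solution of (\ref{Lax}) satisfies
\[
\psi(x,t)=T(y,\lb)\begin{pmatrix}\psi(y,0)\\ \e\psi_x(y,0)\end{pmatrix}.
\]
It is entire in $\lb$ and smooth in $y$, and $\e\partial_yT=-T\left(\begin{smallmatrix}0&1\\ \lb-u_0(y)&0\end{smallmatrix}\right)$.

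Suppose that a matrix $F(y,\lb)$ is analytic in $\lb$, has determinant $1$, and satisfies
\begin{equation}\label{res}
\e\partial_yF=\begin{pmatrix}0&1\\ \lb-u_0(y)+\varrho(y,\lb)&0\end{pmatrix}F .
\end{equation}
Let $F_1$ be its first row. Then
\[
\e\partial_y(TF)=\varrho\,(TF)\,F^{-1}\begin{pmatrix}0\\1\end{pmatrix}F_1,\qquad F^{-1}\begin{pmatrix}0\\1\end{pmatrix}=\begin{pmatrix}-F_{12}\\F_{11}\end{pmatrix}.
\]
We substitute $y=Y(\lb)$. Since $Y$ is Lipschitz, the resulting function of $\lb$ satisfies
\begin{equation}\label{dbar0}
|\bar\partial(TF)|\le C\e^{-1}|\varrho|\,|F_1|^2\,|TF|.
\end{equation}

For $\lb\in\C\setminus\R$, let $P(y,\lb)$ be the matrix with first row
\[
\frac{1}{\sqrt2}(\lb-u_0(y))^{-1/4}\Big(e^{(G(\lb)-S(y,\lb))/\e},\ e^{-(G(\lb)-S(y,\lb))/\e}\Big),
\]
and with second row $\e\partial_y$ of the first. It has determinant $1$ and satisfies (\ref{res}) with
\[
\varrho=\e^2\left(\frac{u_0''}{4(\lb-u_0)}+\frac{5u_0'^2}{16(\lb-u_0)^2}\right).
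\]
At $y=Y(\lb)$ the exponent $G-S$ is purely imaginary, by the definition of $Y$. By Lemma \ref{lemma Y}, the first row of $P$ is then $\bigO(d^{-1/4})$, and
\begin{equation}\label{PN}
P=N(\lb-u_0(Y))\big(I+\bigO(\e d^{-3/2})\big)e^{(G-S)\sigma_3/\e}.
\end{equation}

Let $\lb$ be real and let $y$ be close to $Y(\lb)$. On a band we have $(G-S)_+=-(G-S)_-$ by (B). On $\Gamma_j$ we have $(G-S)_+-(G-S)_-=2i\Omega_j$. It follows that $P$ has exactly the jumps (\ref{jumps}).

\subsection{Local parametrices}

Translate a zero of $D$ to the origin, and use the notation of (\ref{edge})--(\ref{Theta}).

\begin{lemma}\label{lemma local}
Near the origin there is a matrix $\widehat P(y,\lb)$ with the following properties.
\begin{itemize}
\item[(a)] $\det\widehat P=1$, and $\widehat P$ satisfies (\ref{res}) with $\varrho=u_0(y)+by$.
\item[(b)] $\widehat P(\Pinf)^{-1}$ is analytic in $\lb$ near $0$.
\item[(c)] At $y=Y(\lb)$, the first row of $\widehat P$ is $\bigO(d^{-1/4})$ for $d\le2\e^{1/2}$, and
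\[
\widehat P=P\big(I+\bigO(\e^{1/4})\big),\qquad\mbox{for $\e^{1/2}\le d\le2\e^{1/2}$.}
\]
\end{itemize}
\end{lemma}
\begin{proof}
We put $\widehat P=Ze^{\pm i\Omega_*\sigma_3/\e}$ for $\pm\eta>0$, with $Z$ as follows. If $b=0$, we take $Z=N(\lb)e^{\Theta(y,\lb)\sigma_3/\e}$. If $b\neq0$, let
\[
\ell=(|b|\e)^{2/3},\qquad\zeta=\frac{\lb+by}{\ell},\qquad\zeta_*=\frac{\kappa\lb}{\ell},\qquad\mathcal A=\begin{pmatrix}\Ai&\Bi\\ \Ai'&\Bi'\end{pmatrix},
\]
and let $\Sigma=I$ if $\kappa>0$ and $\Sigma=\sigma_3$ if $\kappa<0$. Define
\[
Z_0=\ell^{-\sigma_3/4}\mathcal A(\zeta)\,\Sigma\,\mathcal A(\zeta_*)^{-1}N(\zeta_*)\,\Sigma .
\]
We take $Z=Z_0$ if $b>0$, and $Z=\sigma_3Z_0\sigma_1$ if $b<0$.

Property (a) is the Airy equation, or is immediate if $b=0$. In all cases $Z$ has the jump $-i\sigma_1$ on the band and no jump on the gap. So $\widehat P$ has the jumps (\ref{jumps}), and $\widehat P(\Pinf)^{-1}$ has an isolated singularity of size $\bigO(d^{-1/2})$. This singularity is removable, which gives (b).

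For (c) we may assume $\eta>0$, by symmetry. If $b=0$, (c) follows from (\ref{edge}) and (\ref{PN}). Let $b\neq0$. By Lemma \ref{lemma Y}, $|\zeta|\asymp|\zeta_*|\asymp d/\ell$. If $d\le\ell$, the Airy matrices are bounded and the first row is $\bigO(d^{-1/4})$. For $d\geq\ell$ we use the classical asymptotics \cite[Chapter 11]{Olver}
\[
\mathcal A(\zeta)B=N(\zeta)\big(I+\bigO(|\zeta|^{-3/2})\big)e^{-\frac23\zeta^{3/2}\sigma_3}.
\]
For any $\delta>0$, these hold with
\[
B=\sqrt{\frac\pi2}\begin{pmatrix}2&-i\\0&1\end{pmatrix}\ \mbox{ for }0\le\arg\zeta\le\pi-\delta,\qquad B=\sqrt{\frac\pi2}\begin{pmatrix}1&-i\\-i&1\end{pmatrix}\ \mbox{ for }\frac\pi2\le\arg\zeta\le\pi .
\]
In the conjugate sectors, $B$ is replaced by $\bar B=\sigma_3B\sigma_3$.

By the last part of Lemma \ref{lemma Y}, $\delta$ can be chosen so that, for each $\lb$, one of these two sectors contains both $\zeta$ and $\zeta_*$ (or $\bar\zeta_*$ if $\kappa<0$). So the asymptotics hold for $\mathcal A(\zeta)B$ and $\mathcal A(\zeta_*)\Sigma B\Sigma$ with the same $B$. Using also $\sigma_3N\sigma_1=N$, we obtain for both signs of $b$
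\[
Z=N(\lb+bY)\big(I+\bigO(\e d^{-3/2})\big)e^{\Theta\sigma_3/\e}\big(I+\bigO(\e d^{-3/2})\big).
\]
By (\ref{edge}), $\Theta/\e=(G-S-i\Omega_*)/\e+\bigO(d^{5/2}/\e)$, and the main term is purely imaginary. Also $N(\lb+bY)=N(\lb-u_0(Y))(I+\bigO(d))$. Comparison with (\ref{PN}) proves (c).
\end{proof}

\subsection{The $\bar\partial$-RH problem}

Let $\chi$ be a smooth function of $d/\e^{1/2}$ with values in $[0,1]$, equal to $1$ for $d\le\e^{1/2}$ and to $0$ for $d\geq2\e^{1/2}$. Define the row vector
\begin{equation}
M(\lb)=T(Y(\lb),\lb)\Big[(1-\chi(\lb))P(Y(\lb),\lb)+\chi(\lb)\widehat P(Y(\lb),\lb)\Big].
\end{equation}

\subsubsection*{$\bar\partial$-RH problem for $M$:}
\begin{itemize}
\item[(a)] In $\C\setminus\R$ we have $|\bar\partial M|\le C\beta|M|$, where $C$ does not depend on $\e$ and
\[
\beta(\lb)=\begin{cases}\min(\e^{-1}d^{3/2},\ \e d^{-5/2}),&d\le1,\\ \e d^{-3/2}(1+|Y(\lb)|)^{-2},&d>1.\end{cases}
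\]
\item[(b)] $M$ has the jumps (\ref{jumps}), and $R=M(\Pinf)^{-1}$ extends to a locally Lipschitz function on $\C$.
\item[(c)] For fixed $\e$, as $\lb\to\infty$,
\begin{equation}\label{Minf}
M=\frac{\lb^{-1/4}}{\sqrt2}\Big((1,1)+\bigO(\lb^{-1/2})\Big),\qquad2\lb^{1/2}M_1M_2=1+\frac{u(x,t,\e)}{2\lb}+\bigO(\lb^{-3/2}).
\end{equation}
\end{itemize}

To verify (a), apply (\ref{dbar0}) to $P$ and to $\widehat P$. For the latter, $\varrho=\bigO(d^2)$. On the annuli where $\chi$ is not constant, Lemma \ref{lemma local}\,(c) shows that $|TP|$ and $|T\widehat P|$ are comparable to $|M|$, and that the additional term $\bar\partial\chi\,(T\widehat P-TP)$ is $\bigO(\e^{-1/4})|M|$. Property (b) follows from the jumps of $P$, Lemma \ref{lemma local}\,(b), and the Lipschitz continuity of $Y$.

For (c), recall that $u(\cdot,t,\e)$ is a Schwartz function. The Jost solutions $f_1\sim e^{-(kx-4k^3t)/\e}$ as $x\to+\infty$ and $f_2\sim e^{(kx-4k^3t)/\e}$ as $x\to-\infty$ solve both equations in (\ref{Lax}). For fixed $x,t,\e$, they equal these exponentials times $1+\bigO(k^{-1})$ as $k\to\infty$ in $\Re k>0$.

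For large $|\lb|$, $\Re S$ is increasing in $y$, and the residual of $P$ satisfies $\int_\R|\varrho|dy=\bigO(\lb^{-1})$. The Volterra iteration of Liouville-Green theory \cite[Chapter 6]{Olver} therefore gives a solution $F$ of (\ref{res}) with $\varrho=0$ such that
\[
F(y)=P(y,\lb)\,e^{(S-G)\sigma_3/\e}\big(I+\bigO(\lb^{-3/2})\big)e^{(G-S)\sigma_3/\e},
\]
uniformly in $y$. Its first and second columns are asymptotic to those of $P$ as $y\to+\infty$ and $y\to-\infty$ respectively. Hence $TF=(c_1f_1,c_2f_2)(x,t)$, with $c_{1,2}=2^{-1/2}\lb^{-1/4}e^{\pm G/\e}(1+\bigO(k^{-1}))$. Taking $y=Y(\lb)$, we get
\[
M=(c_1f_1,\ c_2f_2)\big(I+\bigO(\lb^{-3/2})\big),
\]
and the first formula in (\ref{Minf}) follows.

The Wronskian of $c_1f_1$ and $c_2f_2$ is constant in $t$ and equals $\det F=1+\bigO(\lb^{-3/2})$. The same Liouville-Green estimate, applied to the potential $u(\cdot,t,\e)$, shows that their product divided by their Wronskian is $\frac12(\lb-u(x,t,\e))^{-1/2}(1+\bigO(\lb^{-3/2}))$. This gives the second formula.

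\subsection{Final estimates}

By (\ref{Minf}), $R\to(1,0)$ at infinity, and the Cauchy-Pompeiu formula gives
\begin{equation}\label{CP}
R(\lb)=(1,0)+\frac1\pi\iint_\C\frac{\bar\partial M(w)\,\Pinf(w)^{-1}}{\lb-w}\,d^2w .
\end{equation}
The norm $\|M\|=\sup d(\lb)^{1/4}|M(\lb)|$ is finite for each $\e$, by (b) and (c). Multiply (\ref{CP}) on the right by $\Pinf(\lb)$, and use (a) and (\ref{kernel}). We obtain
\[
\|M\|\le C+C\|M\|\sup_\lb\iint_\C\beta(w)\left(\frac1{|w-\lb|}+\frac1{d(w)}\right)d^2w .
\]
Decomposing into dyadic annuli around the $\lb_j$, we bound the integral by a constant times
\[
\int_0^1\min(\e^{-1}r^{3/2},\e r^{-5/2})dr+\e\int_1^\infty r^{-3/2}dr=\bigO(\e^{1/4}).
\]
So $\|M\|\le C$ for small $\e$.

By (\ref{Yfar}), the integral of $(1+|Y|)^{-2}$ over the circle $|w|=r$ with respect to arc length is bounded for large $r$. Consequently
\[
\iint_\C|\bar\partial R|\le C\iint_\C\beta\max(d^{-1/2},1)\le C\int_0^1\min(\e^{-1}r^{2},\e r^{-2})dr+C\e=\bigO(\e^{1/2}).
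\]
Now let $\lb\to+\infty$ along the real line. In the disk $|w-\lb|\le\lb/10$ we have $|Y(w)|\geq c\lb$, so this disk contributes $\bigO(\lb^{-5/2})$ to (\ref{CP}). Outside the disk we use dominated convergence, and we find
\[
R(\lb)=(1,0)+R_1\lb^{-1}+o(\lb^{-1}),\qquad R_1=\bigO(\e^{1/2}).
\]

Thus $M=\big((1,0)+(a_1,a_2)\lb^{-1}+o(\lb^{-1})\big)N(\lb)$, where $(a_1,a_2)$ is the sum of $R_1$ and the first row of $P_1$. Substituting this in (\ref{Minf}) gives $u=4a_1-2a_2^2$. In the same way, (\ref{U}) gives $U=4P_{1,11}-2P_{1,12}^2$. Since $P_1$ is bounded, $u=U+\bigO(\e^{1/2})$. This proves Theorem \ref{thm main}.

\section{Whitham equations and gradient catastrophes}\label{sec W}

\subsection{Proof of Theorem \ref{thm W}\,(i)}

By Lemma \ref{lemma Lambda}\,(iii), $Y|_\R$ depends continuously on $(x,t)$. For $(x,t)$ near $(x_0,t_0)$, all zeros of $D$ therefore lie in small charts around the $\lb_j(x_0,t_0)$, and $D$ changes sign in each chart. By Lemma \ref{lemma Q}, $Q$ has exactly one zero in each chart, and this zero is simple. So $(x,t)$ is regular with the same genus, and the $\lb_j$ are continuous.

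The parameters $b$ and $\kappa$ vary continuously, and the remainder in (\ref{edge}) is uniform by Lemma \ref{lemma Q}\,(i). Away from the $\lb_j$, the functions $v_y$ and their harmonic reflections vary continuously by (\ref{Lip}). All constants in Lemmas \ref{lemma Y} and \ref{lemma local} and in (\ref{kernel}) are thus locally uniform, and so is the error in (\ref{main}).

By (\ref{Lip}), the difference quotients of $h-h_0$ in a direction $(\dot x,\dot t)$ are bounded. By (G) and (B), every limit of the difference quotients of $h$ is harmonic off the closed bands and vanishes on the bands. It differs from $\Re(\dot xp_1+\dot tp_3)$ by a bounded function, and hence equals it by the maximum principle. This gives $\partial_xG=p_1$ and $\partial_tG=p_3$.

Finally, a critical point $\xi$ of $u_0$ equals some $Y(\lb_j)$ only if $\Lambda(\xi;x,t)=u_0(\xi)$. For given $t$ this happens for at most one $x$, by Lemma \ref{lemma Lambda}\,(iii).

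\subsection{Proof of Theorem \ref{thm W}\,(ii)}

We first identify $G$ at time $t_c$. Let
\[
G_\xi(\lb)=S(\xi,\lb)-4t_c(\lb-u_0(\xi))^{3/2},\qquad\mbox{so that}\qquad\partial_\xi G_\xi=\big(1+6t_cu_0'(\xi)\big)(\lb-u_0(\xi))^{1/2}.
\]
The factor $1+6t_cu_0'$ is nonnegative, and $G_\xi$ satisfies (a) and (c) with $x=\xi+6t_cu_0(\xi)$. The Laplacian of $\Re G_\xi$ has the density $n^*(\xi,\lb)=n(\xi,\lb)+12t_c\sqrt{(u_0(\xi)-\lb)^+}$.

For almost every real $\lb$, the two plane curves
\[
\xi\mapsto\big(\Re G_\xi(\lb),n^*(\xi,\lb)\big),\qquad\xi\mapsto\big(s(\xi,\lb),n(\xi,\lb)\big)
\]
are nondecreasing in both coordinates and coincide whenever $u_0(\xi)=\lb$. On an interval where $u_0<\lb$ they lie on the same horizontal line, and on an interval where $u_0>\lb$ they lie on the same vertical line. The second curve is unbounded at both ends, so it contains the first. Hence $(\Re G_\xi-s(y,\cdot))(n^*(\xi,\cdot)-n(y,\cdot))\geq0$ for all $y$, which gives (b). Therefore $G(\cdot;x_c,t_c)=G_{\xi_c}$.

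Let $\lb_*$ be a zero of $D$ at $(x_c,t_c)$, and put $y=Y(\lb_*)$. Then
\[
v_y=\Re\big[G_{\xi_c}-G_y-4t_c(\lb-\lb_*)^{3/2}\big].
\]
The zero of $1+6t_cu_0'$ at $\xi_c$ is isolated. So if $y\neq\xi_c$, then $|v_y(\lb_*+i\eta)|\geq c\eta$ for small $\eta$, which contradicts Lemma \ref{lemma Lambda}\,(ii). The only zero of $D$ is therefore $u_c$. In a chart around it, (\ref{Sf}) gives
\[
v(\lb)=-\int_{u_c}^\lb(\lb-w)^{1/2}\big(f_L'(w)+6t_c\big)dw,\qquad\lb>u_c.
\]
Hence $Q=(v')^2$ vanishes at $u_c$ to order exactly $2m+1$.

For $(x,t)$ near $(x_c,t_c)$, all zeros of $D$ lie in a small interval around $u_c$. By Lemma \ref{lemma Q}\,(i) and Rolle's theorem, $Q$ has at most $2m+1$ zeros in this interval, counted with multiplicity. At a regular point of genus $g$, $Q$ vanishes at $\lb_0,\dots,\lb_{2g}$. In each of the $g$ bounded gaps, $v$ has an interior maximum, at which $Q=(v')^2$ has a zero of multiplicity at least $2$. So $4g+1\le2m+1$, that is, $g\le m/2$.

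\end{document}
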